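# A sharp Ricci pinching theorem for manifolds with or without boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xia and Zheng proved that a complete Ricci-pinched 3-manifold with pinched convex boundary and superquadratic volume growth is a half-space. They asked whether "compact or flat" holds without the volume assumption. We prove that it does, even if the pinching constant decays like a nonincreasing function $\rho(r)$ with $\int^\infty\rho(r)\,dr/r=\infty$. This condition is sharp, and the result is new also for empty boundary. The proof uses an isoperimetric problem for maps of the 2-sphere. In particular, it proves Hamilton's pinching conjecture without Ricci flow. We also prove the boundary theorem in all higher dimensions under PIC1 pinching.

## 1. Introduction

Manifolds are smooth and connected, and $S$ denotes scalar curvature. The second fundamental form $\mathrm{II}$ of the boundary is nonnegative for convex domains, and $H_\partial=\operatorname{tr}\mathrm{II}$. Given a base point $p$, we write $r=d(p,\cdot)$.

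### Known results

Hamilton conjectured that a complete boundaryless 3-manifold with $\mathrm{Ric}\ge\rho Sg\ge0$, for a constant $\rho>0$, is compact or flat. After work of Chen–Zhu [CZ], this was proved using Ricci flow by Lott [Lo], Deruelle–Schulze–Simon [DSS] and Lee–Topping [LT]. Proofs without Ricci flow are known under Euclidean volume growth [HK, BMOP, CXZ] and under superquadratic volume growth [BLOP].

Deruelle–Lee–Schulze–Simon–Topping [DLSST] proved the analogue in all dimensions for PIC1 pinching. Logarithmically decaying pinching constants were treated by Liu–Ni [LN] for certain Kähler manifolds of Euclidean volume growth; see also [Ni] for convex hypersurfaces.

Xia and Zheng [XZ] considered complete 3-manifolds with nonempty boundary satisfying $\mathrm{Ric}\ge\rho Sg\ge0$ and $\mathrm{II}\ge\rho H_\partial g\ge0$, with $\rho>0$ constant. They proved that such a manifold is $\mathbb R^3_+$ if $|B(p,t)|\asymp t^{1+\alpha}$ for some $\alpha\in(1,2]$. They asked whether it is always compact or flat.

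### New results

**Theorem A.** Let $(M^3,g)$ be complete and noncompact, with possibly empty boundary. Let $\rho:[0,\infty)\to(0,1]$ be nonincreasing, and suppose
$$\mathrm{Ric}\ge\rho(r)Sg\ge0\ \text{ on }M,\qquad \mathrm{II}\ge\rho(r)H_\partial\, g\ge0\ \text{ on }\partial M.\tag{1}$$
If
$$\int_1^\infty\frac{\rho(t)}t\,dt=\infty,\tag{2}$$
then $M$ is flat and $\partial M$ is totally geodesic.

Constant $\rho$ answers the question of [XZ]. Functions such as $\rho(t)\sim c/\log t$ or $c/(\log t\,\log\log t)$ are also allowed, so the theorem strengthens the boundaryless theorem of [Lo, DSS, LT] as well. Condition (2) is sharp, separately in the interior and on the boundary (Proposition 7).

Theorem A follows from a local estimate that allows errors in the pinching.

**Theorem B.** There is an absolute constant $C$ with the following property. Let $(X^3,g)$ be noncompact, oriented and without boundary, but not necessarily complete. Suppose that $B(p,R)$ has compact closure, and that on this ball
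$$S\ge-R^{-2},\qquad \mathrm{Ric}\ge\big(\rho(r)S-R^{-2}\big)g,$$
where $\rho:[0,R]\to[0,1]$ is nonincreasing. Let $0<r_0<R$ and $0<D<1$. Suppose $B(p,r_0)$ contains a smooth closed 3-ball $\Omega_0$ with
$$|\partial\Omega_0|\le r_0^2,\qquad \frac{|\partial\Omega_0|^3}{36\pi|\Omega_0|^2}\le1-D.\tag{3}$$
Then
$$\int_{r_0}^R\frac{\rho(t)}t\,dt\le C\log\frac2D .$$

For constant $\rho>0$ this is a Bonnet–Myers type bound, $R\le r_0(2/D)^{C/\rho}$.

For the next result, let $\mathcal I$ be the curvature tensor of the unit sphere and $\mathcal C$ the PIC1 cone, recalled in Section 6.

**Theorem C.** Let $(M^n,g)$, $n\ge4$, be complete and noncompact with nonempty boundary. Suppose that for some $\varepsilon\in(0,\frac1{n(n-1)})$,
$$\mathrm{Rm}-\varepsilon S\,\mathcal I\in\mathcal C,\qquad \mathrm{II}\ge\varepsilon H_\partial\, g\ge0 .$$
Then $M$ is flat and $\partial M$ is totally geodesic.

**Corollary D.** In Theorems A and C, if $\partial M\neq\emptyset$, the universal cover of $M$ is a Euclidean half-space or slab. If moreover $\limsup_{t\to\infty}t^{1-n}|B(p,t)|=\infty$, then $M=\mathbb R^n_+$.

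Theorem C uses the main theorem of [DLSST]. Theorems A and B use none of the pinching theorems above.

### Method

Huisken and Koerber [HK] combined Gauss–Bonnet with pinching along inverse mean curvature flow. In that argument and its potential-theoretic versions the level surfaces may be tori, and the volume assumption is used to handle this case.

We instead maximize the algebraic enclosed volume among *maps of the sphere* with bounded energy, so tori never occur. A second variation argument, in the spirit of Bavard–Pansu [BP] and Bray [Br], shows that the isoperimetric deficit grows by a factor $1+\rho/16$ from one scale to the next. Since the deficit is less than $1$, the sum of the pinching constants over all scales is bounded.

## 2. An isoperimetric problem for spheres

In Sections 2 and 3, $(N^3,g)$ is a closed oriented manifold and $\omega$ is a smooth 2-form on $N$. Write $d\omega=\zeta\,\mathrm{vol}_g$. Embed $N$ isometrically in a Euclidean space and extend $\omega$ with compact support. For $u\in W^{1,2}(\mathbb S^2,N)$ put
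$$E(u)=\frac12\int|du|^2,\qquad V(u)=\int u^*\omega .$$
Both are invariant under orientation-preserving conformal reparametrization. Since $|V|\le CE$, the profile
$$J(a)=\sup\{V(u):E(u)\le a\}$$
is finite.

By Wente's inequality [We, BC], the expression $T(\alpha,\beta,\gamma)=\int_{\mathbb S^2}\alpha\,d\beta\wedge d\gamma$ extends to an alternating trilinear form on $W^{1,2}(\mathbb S^2)$ with
$$|T(\alpha,\beta,\gamma)|\le C\|d\alpha\|_2\|d\beta\|_2\|d\gamma\|_2.\tag{4}$$
As $V(u)=\sum_{i<j}T(\omega_{ij}(u),u^i,u^j)$, we also have $|V|\le CE^{3/2}$.

Throughout this section, $F\in C^1[0,\infty)$ satisfies $F(0)=0$ and $F'(0)>0$, and is smooth with $F''>0$ on $(0,\infty)$. We assume that, for some $b>0$,
$$\sup\Big\{\frac{V(u)}{F(E(u))}:0<E(u)\le b\Big\}=1.\tag{5}$$

**Lemma 1.** The supremum in (5) is attained.

*Proof.* We use concentration-compactness, as in [BC, Li]. Smooth maps are dense in $W^{1,2}(\mathbb S^2,N)$ [SU]. Hence there are smooth $u_k$ with $E(u_k)\to A\le b$ and $V(u_k)/F(E(u_k))\to1$. We have $A>0$, because $|V|\le CE^{3/2}$ and $F'(0)>0$.

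By Hersch's balancing lemma [He], after conformal reparametrization the measures $\mu_k=\frac12|du_k|^2dA$ have centre of mass $0\in\mathbb R^3$. Pass to a subsequence such that $u_k\to u$ weakly in $W^{1,2}$ and almost everywhere, and $\mu_k\rightharpoonup\mu$. The measure $\mu$ has mass $A$ and centre of mass $0$.

*Step 1: $\mu$ has no atoms.* Suppose it has an atom of mass $m>0$. Balancing gives $m\le A/2$. Fix a small $\delta>0$. In a conformal coordinate $z$ centred at the atom, choose $s$ with $\mu\{0<|z|\le2s\}<\delta$. For large $k$ there is a circle $|z|=t_k\in[s,2s]$ on which $\int|\partial_\theta u_k|^2d\theta\le3\delta$.

The Euclidean harmonic extension of this curve has diameter $O(\sqrt\delta)$ and energy $O(\delta)$. Projecting it to $N$ gives a filling disc of energy $O(\delta)$. Cut $u_k$ along the circle and cap the two pieces with this disc, using opposite orientations. We obtain maps $u_k',u_k''$ of the sphere with
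$$V(u_k)=V(u_k')+V(u_k''),\qquad E(u_k')\le m+C\delta,\qquad E(u_k'')\le A-m+C\delta .$$
Both energies are below $b$ when $\delta$ is small. Apply (5), then let $k\to\infty$ and $\delta\to0$. This gives $F(A)\le F(m)+F(A-m)$, contradicting strict convexity and $F(0)=0$.

*Step 2: $V(u_k)\to V(u)$.* Write a term of $V(u_k)$ as $T(\alpha+\alpha_k,\beta+\beta_k,\gamma+\gamma_k)$, where $T(\alpha,\beta,\gamma)$ is the corresponding term of $V(u)$. The functions $\alpha_k,\beta_k,\gamma_k$ are uniformly bounded and tend to zero weakly in $W^{1,2}$ and almost everywhere. Expand by trilinearity.

Terms containing exactly one of these sequences tend to zero by (4) and weak convergence. Next, $T(\alpha_k,\beta_k,\gamma)\to0$, because $\alpha_k\,d\gamma\to0$ in $L^2$. By antisymmetry the same holds for all terms containing exactly two of the sequences.

For the last term, fix $\delta>0$. By Step 1 there are finitely many smooth functions $\phi_i$ with $\sum\phi_i^3=1$, whose supports have $\mu$-measure at most $\delta$ and overlap bounded independently of $\delta$. Terms in which a derivative falls on $\phi_i$ tend to zero, so
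$$T(\alpha_k,\beta_k,\gamma_k)=\sum_iT(\phi_i\alpha_k,\phi_i\beta_k,\phi_i\gamma_k)+o(1).$$
Also $\limsup_k\|d(\phi_i\alpha_k)\|_2^2\le C\mu(\operatorname{supp}\phi_i)$, and likewise for $\beta_k$ and $\gamma_k$. By (4),
$$\limsup_k|T(\alpha_k,\beta_k,\gamma_k)|\le C\sum_i\mu(\operatorname{supp}\phi_i)^{3/2}\le CA\sqrt\delta .$$
This proves Step 2.

Thus $V(u)=F(A)>0$ and $0<E(u)\le A$. Since $F$ is strictly increasing, (5) forces $E(u)=A$. ∎

By a *branched sphere* we mean a smooth nonconstant weakly conformal map $u:\mathbb S^2\to N$ with bounded mean curvature such that, near each zero of $du$, we have $u_z=z^k\xi$ with $\xi$ smooth and nonvanishing. This notion is invariant under conformal changes of $g$.

Away from the finitely many branch points, let $\nu$, $h$, $H=\operatorname{tr}h$ and $K$ be the unit normal, second fundamental form, mean curvature and Gauss curvature. Let $\mathring h$ be the trace-free part of $h$. Near a branch point the induced metric is $|z|^{2k}$ times a smooth conformal metric. So $K$ is integrable, and Gauss–Bonnet gives
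$$\int K\,dA=4\pi+2\pi\sum k_i\ge4\pi,\tag{6}$$
where the $k_i$ are the branch orders. The Gauss equation is
$$2K=S-2\,\mathrm{Ric}(\nu,\nu)+\tfrac12H^2-|\mathring h|^2.\tag{7}$$
In particular $|h|^2$ is integrable. Define
$$W=\int H^2\,dA,\qquad Q=\int\big(\mathrm{Ric}(\nu,\nu)+|\mathring h|^2\big)\,dA .$$

**Lemma 2.** Suppose $u$ attains (5) and $A=E(u)<b$. Put $\Lambda=1/F'(A)$. Then $u$ is a branched sphere of area $A$ with $H=\Lambda\zeta$, and
$$Q\le\Big(\frac{AF''(A)}{F'(A)}-\frac12\Big)W+\Lambda A\sup|\nabla\zeta|.\tag{8}$$

*Proof.* The map $u$ locally maximizes $V-F\circ E$, so it is a critical point of $E-\Lambda V$. Rivière's theorem [Ri] states that $W^{1,2}$ critical points of the Dirichlet energy plus the integral of a smooth 2-form, from a surface to a closed manifold, are continuous. Standard regularity for continuous solutions then gives smoothness.

In a conformal coordinate $z=x+iy$, the Euler–Lagrange equation is
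$$\nabla_xu_x+\nabla_yu_y=-\Lambda\zeta\,u_x\times u_y,\qquad\text{that is,}\qquad \nabla_{\bar z}u_z+\tfrac i2\Lambda\zeta\,u_{\bar z}\times u_z=0 .$$
Therefore $\langle u_z,u_z\rangle dz^2$ is holomorphic on $\mathbb S^2$ and vanishes, so $u$ is weakly conformal.

The equation also places $u_z$ in the kernel of a smooth complex-linear Cauchy–Riemann operator on $u^*TN\otimes\mathbb C$. By the Koszul–Malgrange theorem, such an operator defines a holomorphic structure. Hence $u_z=z^k\xi$ near each zero, with $\xi$ smooth and nonvanishing. With $\nu$ in the direction of $u_x\times u_y$, the equation gives $H=\Lambda\zeta$.

Let $\psi$ be smooth and zero near the branch points, and put $u_t=\exp_u(t\psi\nu)$. Let $A(t)$ be the area of $u_t$ and let $V(t)=V(u_t)$. We claim that $V(t)\le F(A(t))$ for small $t$. To see this, uniformize the smooth metric $u_t^*g+s\,g_{\mathbb S^2}$, where $s>0$. This gives an orientation-preserving reparametrization of $u_t$ whose energy is at most the area of that metric. This area tends to $A(t)<b$ as $s\to0$, and $V$ is unchanged. So (5) proves the claim.

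Equality holds at $t=0$. Differentiating twice gives
$$(A-\Lambda V)''(0)\ge-\frac{F''(A)}{F'(A)}A'(0)^2.$$
By the first and second variation formulas, this reads
$$\int\Big(|\nabla\psi|^2-\big(|h|^2+\mathrm{Ric}(\nu,\nu)+\Lambda\partial_\nu\zeta\big)\psi^2\Big)dA\ge-\frac{F''(A)}{F'(A)}\Big(\int H\psi\,dA\Big)^2 .$$
Using logarithmic cutoffs at the branch points, let $\psi\to1$ with $0\le\psi\le1$ and $\int|\nabla\psi|^2dA\to0$. Now (8) follows from $(\int H\,dA)^2\le AW$ and $|h|^2=|\mathring h|^2+H^2/2$. ∎

## 3. Growth of the isoperimetric deficit

**Lemma 3.** Let $\rho\in(0,1]$ and $\kappa>0$ be constants. Assume that $|\zeta|\le1$ and $|\nabla\zeta|\le\kappa$. Assume also that every branched sphere with area $A\le\kappa^{-2}$ and $W\le16\pi$ satisfies
$$Q\ge\rho\,(8\pi-W/2)-\kappa\sqrt A.\tag{9}$$
Let $a>0$ and $v\in(0,1)$ satisfy
$$J(a)\ge\frac{a^{3/2}}{\sqrt{36\pi v}},\qquad \kappa\sqrt a\le\frac{\rho(1-v)}{10}.$$
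Define $v'$ by $1-v'=(1+\rho/16)(1-v)$. Then $v'>0$ and
$$J(4a)\ge\frac{(4a)^{3/2}}{\sqrt{36\pi v'}}.$$

*Proof.* Put $\sigma=\rho(1-v)/8$, and take any $w\in(0,v)$ with $w\ge v-\sigma$. Since $2\log2>1$, there is a smooth nonincreasing function $q:[0,\infty)\to[w,v]$ with
$$q=v\ \text{ on }[0,a],\qquad q=w\ \text{ on }[2a,\infty),\qquad |tq'(t)|\le2\sigma .$$
Define
$$f(t)=\int_0^t\sqrt{\frac{s}{16\pi q(s)}}\,ds .$$
Then
$$f(a)=\frac{a^{3/2}}{\sqrt{36\pi v}}\le J(a),\qquad 0\le\frac{tf''}{f'}-\frac12=\frac{|tq'|}{2q}\le\frac\sigma q .$$

For $\delta>0$ let
$$\lambda=\sup\Big\{\frac{V(u)}{f(E(u))+\delta E(u)}:0<E(u)\le4a\Big\}.$$
This is finite, and $\lambda\ge f(a)/(f(a)+\delta a)$. Take $\delta$ so small that $\lambda^{-2}\le1+(1-v)/4$. The function $F(t)=\lambda(f(t)+\delta t)$ satisfies the assumptions of Section 2 with $b=4a$. Let $u$ be a maximizer given by Lemma 1, and let $A=E(u)$.

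Suppose $A<4a$. By Lemma 2 and $|\zeta|\le1$,
$$W\le\Lambda^2A\le\frac{16\pi q(A)}{\lambda^2}\le16\pi\Big(v+\frac{1-v}4\Big)<16\pi .$$
Also $A\le\kappa^{-2}$, so (9) gives
$$Q\ge6\pi\rho(1-v)-\kappa\sqrt A .$$
On the other hand, $F''/F'\le f''/f'$ and $\lambda^{-2}\le5/4$, so (8) gives
$$Q\le\frac{\sigma}{q(A)}\cdot\frac{16\pi q(A)}{\lambda^2}+4\sqrt\pi\,\kappa\sqrt A\le\frac{5\pi}2\rho(1-v)+4\sqrt\pi\,\kappa\sqrt A .$$
These two inequalities are incompatible, because $\kappa\sqrt A\le\rho(1-v)/5$.

Hence $A=4a$ and $J(4a)\ge F(4a)$. Letting $\delta\to0$, we get
$$J(4a)\ge f(4a)\ge\frac{(4a)^{3/2}}{\sqrt{36\pi}}\Big(\frac{2^{-3/2}}{\sqrt v}+\frac{1-2^{-3/2}}{\sqrt w}\Big)\ge\frac{(4a)^{3/2}}{\sqrt{36\pi}}\cdot\frac{v^{-1/2}+w^{-1/2}}2 .$$
If $v\le\sigma$, we could let $w\to0$, contradicting $J(4a)<\infty$. So $v>\sigma$, and we may take $w=v-\sigma$. Then $(v+w)/2=v'>0$, and convexity of $t^{-1/2}$ finishes the proof. ∎

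## 4. Proof of Theorem B

In this section $C$ denotes absolute constants. Rescale so that $r_0=1$. We may assume $R\ge2$. Choose the integer $m$ with $2^{m+1}\le R<2^{m+2}$, and put $\rho_j=\rho(2^{j+1})$ for $0\le j\le m$. Since $\rho$ is nonincreasing and at most $1$, it suffices to prove
$$\sum_{j=0}^m\rho_j\le C\log(2/D).\tag{10}$$

### A closed manifold and a family of metrics

Choose a compact connected smooth domain $\Omega\subset X$ whose interior contains $\overline{B(p,R)}$. Since $X$ is noncompact, $\partial\Omega\ne\emptyset$. Thus $H^3(\Omega;\mathbb R)=0$, and $\mathrm{vol}_g=d\omega$ on $\Omega$ for a smooth 2-form $\omega$.

Let $N$ be the double of $\Omega$ as a smooth manifold. Extend $g$ and $\omega$ from one copy of $\Omega$ to $N$ in any smooth way. Then $d\omega=\eta\,\mathrm{vol}_g$, with $\eta=1$ on $\Omega$.

Fix $j\in\{0,\dots,m\}$ and write $L=2^j$. There is a smooth $\phi_j:N\to[0,1]$, equal to $1$ on $B(p,L)$ and to $0$ outside $B(p,3L/2)$, with
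$$|\nabla\phi_j|\le C/L,\qquad \Delta\phi_j\ge-C/L^2.\tag{11}$$
Indeed, $\mathrm{Ric}\ge-L^{-2}g$ on $B(p,2L)$. By Laplacian comparison, a nonincreasing cutoff function of $r/L$ has these properties in the distributional sense. Smooth it by the heat flow of $N$ for a sufficiently short time. Then compose with a fixed smooth nondecreasing function equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,\infty)$.

For a small $\epsilon>0$, the same for all $j$, define
$$\chi_j=\epsilon+(1-\epsilon)\phi_j,\qquad g_j=\chi_j^{-2}g .$$
Then $g_0\ge g_1\ge\dots\ge g_m$, and all these metrics equal $g$ on $B(p,1)$. The form $\omega$ does not depend on $j$, so the corresponding profiles satisfy
$$J_0\le J_1\le\dots\le J_m.\tag{12}$$

**Lemma 4.** There is an absolute constant $C_0\ge1$ such that, for sufficiently small $\epsilon$, each $(N,g_j,\omega)$ satisfies the hypotheses on $\zeta$ and the inequality (9) of Lemma 3, with $\rho=\rho_j$ and $\kappa=C_02^{-j}$.

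*Proof.* Write $\chi=\chi_j$ and $L=2^j$, and use tildes for quantities computed in $g_j$. The density of $d\omega$ with respect to $g_j$ is $\zeta=\eta\chi^3$. For small $\epsilon$, the following hold on all of $N$:
$$|\zeta|\le1,\quad |d\zeta|_{g_j}\le\frac CL,\quad S\ge-\frac1{L^2\chi^2},\quad \mathrm{Ric}\ge\Big(\rho_jS-\frac1{L^2\chi^2}\Big)g.\tag{13}$$
On $B(p,2L)$ they follow from $\eta=1$, from (11), and from the curvature hypotheses, since there $(\rho(r)-\rho_j)S-R^{-2}\ge-2R^{-2}\ge-L^{-2}$. Outside this ball $\chi=\epsilon$, so they hold for small $\epsilon$ by compactness of $N$.

Consider a branched sphere with $\tilde A=\int\chi^{-2}dA\le L^2$ and $\tilde W\le16\pi$. By (13), $\mathrm{Ric}\ge-2(L\chi)^{-2}g$. So (6) and (7) give
$$\int S\,dA\ge8\pi-W/2-4\tilde A/L^2.$$
Using (13) again,
$$Q\ge\rho_j(8\pi-W/2)-5\tilde A/L^2.\tag{14}$$

The conformal change formulas are
$$\tilde S=\chi^2S+4\chi\Delta\chi-6|\nabla\chi|^2,\qquad \tilde H=\chi H-2\partial_\nu\chi .$$
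With (11) and Cauchy–Schwarz, they give
$$\int\tilde S\,d\tilde A\ge\int S\,dA-C\tilde A/L^2,\qquad |W-\tilde W|\le C\sqrt{\tilde A}/L.\tag{15}$$
Finally, (7) shows that
$$Q=\frac12\int S\,dA+\frac W4+\frac12\int|\mathring h|^2dA-\int K\,dA .$$
The last two integrals are conformally invariant. Hence $\tilde Q\ge Q-C\sqrt{\tilde A}/L$. Combining this with (14) and (15) yields
$$\tilde Q\ge\rho_j(8\pi-\tilde W/2)-C\sqrt{\tilde A}/L,$$
as required. ∎

### Iteration

Put $a_0=|\partial\Omega_0|\le1$ and $v_0=1-D$. A suitably oriented conformal parametrization of $\partial\Omega_0$ has $E=a_0$ and, by Stokes' theorem, $V=|\Omega_0|$. So (3) gives $J_0(a_0)\ge a_0^{3/2}/\sqrt{36\pi v_0}$.

Let $\tau=10C_0\sqrt{a_0}/D$. For $k\ge0$, let $j(k)$ be the least $j\in\{0,\dots,m\}$ with
$$2^j\rho_j\ge2^k\tau,$$
and put $j(k)=m+1$ if there is none. The sequence $j(k)$ is nondecreasing. Let $k_*$ be the first index with $j(k_*)=m+1$.

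For $k=0,\dots,k_*-1$ in turn, apply Lemma 3 to $g_{j(k)}$ with $a=4^ka_0$ and $v=v_k$, and call the output $v_{k+1}$. The lower bound on the profile comes from the preceding step and (12). The smallness condition holds because
$$\kappa\sqrt a=C_02^{k-j(k)}\sqrt{a_0}\le\rho_{j(k)}D/10\le\rho_{j(k)}(1-v_k)/10 .$$
We conclude that
$$1>1-v_{k_*}=D\prod_{k<k_*}\big(1+\rho_{j(k)}/16\big),\qquad\text{so}\qquad\sum_{k<k_*}\rho_{j(k)}\le32\log\frac1D.\tag{16}$$

It remains to account for the other indices. If $j(k)\le j<j(k+1)$, then
$$\rho_j<2^{k+1-j}\tau\le2^{j(k)+1-j}\rho_{j(k)}.$$
The sum of $\rho_j$ over this range is therefore at most $4\rho_{j(k)}$. If $j<j(0)$, then $\rho_j\le\min\{1,2^{-j}\cdot10C_0/D\}$, and these terms sum to at most $C\log(2/D)$. Together with (16), this proves (10) and Theorem B. ∎

## 5. Proof and sharpness of Theorem A

Passing to the orientation cover does not decrease $r$, so it preserves (1). We may therefore assume that $M$ is oriented.

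Let $(X,\hat g)$ be the double of $M$, with the smooth structure given by Fermi coordinates along the seam $\partial M$. If $\partial M=\emptyset$, let $X=M$. Then $X$ is oriented and noncompact, $\hat g$ is continuous, and closed balls are compact. The folding map $X\to M$ is 1-Lipschitz. So (1) holds on both halves with $r$ replaced by $\hat r=d_{\hat g}(p,\cdot)$.

We need the following standard formulas, valid in every dimension. For a metric $dy^2+\gamma_y$, put $\ell=-\frac12\partial_y\gamma$. Then
$$\begin{aligned}\mathrm{Ric}_{yy}&=\operatorname{tr}_\gamma\partial_y\ell+|\ell|^2,\qquad \mathrm{Ric}_{yi}=\partial_i\operatorname{tr}_\gamma\ell-(\operatorname{div}_\gamma\ell)_i,\\ \mathrm{Ric}_{ij}&=\mathrm{Ric}^\gamma_{ij}+\partial_y\ell_{ij}+2(\ell^2)_{ij}-(\operatorname{tr}_\gamma\ell)\,\ell_{ij}.\end{aligned}\tag{17}$$

The next lemma is a pinched version of Perelman's gluing construction [Pe].

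**Lemma 5.** Assume (1). For every relatively compact open set $U\subset X$ and every $\delta>0$, there is a smooth metric $g'$ on $U$ with $|g'-\hat g|_{\hat g}\le\delta$ and
$$S_{g'}\ge-\delta,\qquad \mathrm{Ric}_{g'}\ge\big(\tfrac16\rho(\hat r+1)S_{g'}-\delta\big)g'.$$

*Proof.* By $C^2$ approximation, it suffices to construct a $C^2$ metric near $\overline U$ with arbitrarily small errors. All $O(\cdot)$ terms below are uniform over the relevant compact part of the seam.

Near the seam, $\hat g=dy^2+\gamma_{|y|}$ with $\gamma_y=\gamma_0-2y\,\mathrm{II}+O(y^2)$. Thus $\beta_y=\gamma_{|y|}+2|y|\,\mathrm{II}$ is of class $C^{2,1}$. Define
$$s(y)=\epsilon-\frac{2\epsilon}\pi\cos\frac{\pi y}{2\epsilon}\quad(|y|\le\epsilon),\qquad s(y)=|y|\quad(|y|\ge\epsilon).$$
This function is $C^2$ and satisfies $0\le1-(s')^2\le\epsilon s''$. Put
$$g_\epsilon=dy^2+\beta_y-2s(y)\,\mathrm{II}.$$
It equals $\hat g$ for $|y|\ge\epsilon$, so only the strip $|y|\le\epsilon$ needs checking.

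In the strip, the slice metric is $\gamma_0+O(\epsilon)$, together with two tangential derivatives. Also $\ell=s'\,\mathrm{II}+O(\epsilon)$, together with one tangential derivative, and
$$\partial_y\ell=s''\,\mathrm{II}-\tfrac12\partial_y^2\beta|_{y=0}+O(\epsilon).$$
Let $\mathrm{Ric}^\pm$ be the one-sided Ricci tensors of $\hat g$ at the foot point on the seam. They have the same trace $S_0\ge0$. By (17),
$$\mathrm{Ric}_{g_\epsilon}=\frac{1+s'}2\mathrm{Ric}^++\frac{1-s'}2\mathrm{Ric}^-+s''\big(\mathrm{II}+H_\partial\,dy^2+O(\epsilon H_\partial)\big)+O(\epsilon).$$
Here the quadratic terms in (17) produce an error $O\big((1-(s')^2)|\mathrm{II}|^2\big)$. It has been absorbed into $s''O(\epsilon H_\partial)$, using $|\mathrm{II}|\le H_\partial\le C$.

Let $\rho_*$ be the value of $\rho(\hat r)$ at the foot point. It has a positive lower bound on our compact set. By (1), we have $\mathrm{Ric}^\pm\ge\rho_*S_0\hat g$ and $\mathrm{II}+H_\partial\,dy^2\ge\rho_*H_\partial\,\hat g$ at the foot point. For small $\epsilon$ it follows that
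$$-C\epsilon\le S_{g_\epsilon}\le S_0+3s''H_\partial+C\epsilon,\qquad \mathrm{Ric}_{g_\epsilon}\ge\big(\rho_*S_0+\tfrac12\rho_*s''H_\partial-C\epsilon\big)g_\epsilon .$$
Since $\rho_*\ge\rho(\hat r+1)$ in the strip, the lemma follows. ∎

**Lemma 6.** If $S>0$ somewhere or $H_\partial>0$ somewhere, then $(X,\hat g)$ contains a smooth closed 3-ball $\Omega_0$ with $|\partial\Omega_0|^3<36\pi|\Omega_0|^2$.

*Proof.* If $S>0$ somewhere, then $S(x_0)>0$ at an interior point $x_0$. The standard expansions for the geodesic ball $B_t$ about $x_0$ give
$$\frac{|\partial B_t|^3}{36\pi|B_t|^2}=1-\frac{S(x_0)}{10}t^2+o(t^2).$$

Now suppose $H_0=H_\partial(x_0)>0$. Use normal coordinates $x$ on $\partial M$ at $x_0$, and let $B_t=\{|x|^2+y^2\le t^2\}\subset X$. On $B_t$,
$$\hat g=dx^2+dy^2-2|y|\,\mathrm{II}_{x_0}+O(t^2).$$
Relative to the Euclidean ones, the volume element of $B_t$ and the area element of $\partial B_t$ are respectively
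$$1-|y|H_0+O(t^2),\qquad 1-|y|\big(H_0-t^{-2}\mathrm{II}_{x_0}(x,x)\big)+O(t^2).$$
The Euclidean integrals we need are
$$\int_{B_t}|y|=\frac{\pi t^4}2,\qquad\int_{\partial B_t}|y|=2\pi t^3,\qquad\int_{\partial B_t}|y|\,t^{-2}\mathrm{II}_{x_0}(x,x)=\frac{\pi H_0t^3}2 .$$
So volume and area both equal their Euclidean values times $1-\frac38H_0t+O(t^2)$. The isoperimetric ratio is therefore $1-\frac38H_0t+O(t^2)$.

In either case take $\Omega_0=B_t$ with $t$ small. ∎

**Proof of Theorem A.** Suppose $S\not\equiv0$ or $H_\partial\not\equiv0$, and take $\Omega_0$ from Lemma 6. Fix $r_0$ and $D>0$ such that $\Omega_0\subset B(p,r_0)$ and (3) hold for every metric sufficiently $C^0$-close to $\hat g$.

Given $R>r_0$, apply Lemma 5 on $U=B_{\hat g}(p,4R)$ with $\delta\le R^{-2}$ sufficiently small. Then $\hat r\le2d_{g'}(p,\cdot)$, and $B_{g'}(p,R)$ has compact closure in $U$. Theorem B applies to $(U,g')$ with pinching function $\frac16\rho(2t+1)$. It gives
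$$\int_{r_0}^R\frac{\rho(2t+1)}{6t}\,dt\le C\log\frac2D .$$
The right side does not depend on $R$, which contradicts (2).

Hence $S\equiv0$ and $H_\partial\equiv0$. Since $\mathrm{Ric}$ and $\mathrm{II}$ are nonnegative, both vanish. In dimension three, this means $M$ is flat with totally geodesic boundary. ∎

**Proposition 7 (sharpness).** Let $\rho:[0,\infty)\to(0,1]$ be nonincreasing with $\int_1^\infty\rho(t)\,dt/t<\infty$. There are complete 3-manifolds of cubic volume growth that satisfy (1) outside a compact set, and satisfy (1) everywhere with $c\rho$ in place of $\rho$ for some $c>0$, of each of the following types:

- (a) $\mathrm{Ric}>0$, with boundary either empty or totally geodesic;
- (b) flat, with nonempty strictly convex boundary.

*Proof.* By averaging, choose a smooth $\bar\rho$ with $\rho(t)\le\bar\rho(t)\le\rho(t/2)$ for $t\ge1$. Then $\bar\rho\to0$, and $\bar\rho(t)/t$ is integrable at infinity. Choose a smooth $\psi>0$ on $(0,\infty)$ with $\int_0^\infty\psi=\frac12$ and $\psi=2\bar\rho/t$ for large $t$.

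(a) Take $\psi(t)=t$ near $0$. Solve $f''=-\psi$ with $f(0)=0$ and $f'(0)=1$, so that $f'\to\frac12$. The metric $dt^2+f^2g_{\mathbb S^2}$ on $\mathbb R^3$ is smooth and complete. Its Ricci eigenvalues are positive. They are
$$\frac{2\psi}f\sim\frac{4\bar\rho}{t^2},\qquad \frac\psi f+\frac{1-(f')^2}{f^2}\sim\frac3{t^2}\quad\text{(twice)}.$$
So the least eigenvalue divided by $S$ is asymptotic to $\frac43\bar\rho$. The half-space $\{x_3\ge0\}$ in this metric has totally geodesic boundary.

(b) Take $\psi$ constant near $0$. Solve $f''=\psi$ with $f(0)=f'(0)=0$. Let $M=\{x_3\ge f(t)\}\subset\mathbb R^3$, where $t=(x_1^2+x_2^2)^{1/2}$. The boundary is strictly convex, and the ratio of its principal curvatures is
$$\frac{t\psi}{f'\,(1+(f')^2)}\sim\frac{16}5\bar\rho(t).$$

In both cases, with $p$ the origin, we have $r\ge t$, so (1) holds outside a compact set. Strict positivity on the remaining compact set gives the constant $c$. Both examples have cubic volume growth because $f'\to\frac12$. ∎

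## 6. Higher dimensions and classification

In dimension $n\ge3$, the cone $\mathcal C$ consists of the algebraic curvature tensors $\mathcal R$ with $\mathcal R(\xi,\bar\xi)\ge0$ for every simple $\xi\in\Lambda^2\mathbb C^n$ satisfying $\mathcal I(\xi,\xi)=0$. It is a convex cone containing the nonnegative curvature operators, and its elements have nonnegative Ricci curvature [DLSST, §2]. By its definition, it is preserved under restriction to subspaces of dimension at least three.

We use two known theorems.

- **[DLSST, main theorem].** A complete boundaryless $n$-manifold, $n\ge3$, with $\mathrm{Rm}-\varepsilon S\mathcal I\in\mathcal C$ for some $\varepsilon\in(0,\frac1{n(n-1)})$ is compact or flat.
- **[Ka, Theorems B and C].** Suppose $M$ is complete and noncompact, with $\mathrm{Ric}\ge0$ and $H_\partial\ge0$. If $\partial M$ has a compact component $\Gamma$, then $M$ is isometric to $\Gamma\times[0,\infty)$.

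**Proof of Theorem C.** Taking traces in the pinching condition gives $S\ge0$ and $\mathrm{Ric}\ge(n-1)\varepsilon Sg$.

If $\partial M$ has a compact component, then $M=\Gamma\times[0,\infty)$. The boundary is totally geodesic and $\mathrm{Ric}$ has a kernel, so $S=0$. The double $\Gamma\times\mathbb R$ is smooth, noncompact and PIC1 pinched, hence flat. From now on, assume that every boundary component is noncompact.

*Step 1: each component $\Gamma$ of $\partial M$ is flat and totally geodesic.* The product of any two principal curvatures is at least $\varepsilon^2H_\partial^2$. Since $\dim\Gamma\ge3$, the Gauss equation gives
$$\mathrm{Rm}^\Gamma-(\varepsilon S+\varepsilon^2H_\partial^2)\,\mathcal I\in\mathcal C.\tag{18}$$
On the other hand, with $\mathbf n$ the unit normal,
$$S^\Gamma=S-2\,\mathrm{Ric}(\mathbf n,\mathbf n)+H_\partial^2-|\mathrm{II}|^2\le S+H_\partial^2 .$$
Hence $\mathrm{Rm}^\Gamma-\varepsilon^2S^\Gamma\mathcal I\in\mathcal C$. As $\Gamma$ is complete and noncompact, it is flat by [DLSST]. Taking the trace of (18) now gives $H_\partial=0$, so $\mathrm{II}=0$.

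*Step 2: the doubled metric is smooth.* Write $g=dy^2+\gamma_y$ locally near $\partial M$. We show that $\gamma_y=\gamma_0+O(y^k)$ for every $k$. By Step 1 this holds for $k=2$.

Assume it holds for some $k\ge2$. Since $\gamma_0$ is flat and $\gamma_y$ is smooth, the slices have intrinsic curvature $O(y^k)$ and second fundamental form $\ell=O(y^{k-1})$. By the Gauss equation, the restriction of $\mathrm{Rm}$ to the slices is $O(y^k)$.

Restrict the pinching condition to the slices and take its trace. This gives $S=O(y^k)$. Since $0\le\mathrm{Ric}\le Sg$, also $\mathrm{Ric}=O(y^k)$. The last formula in (17) then gives $\partial_y^2\gamma=O(y^k)$. Therefore $\gamma_y=\gamma_0+O(y^{k+2})$, which completes the induction.

Thus $dy^2+\gamma_{|y|}$ is smooth. The double of $M$ is a smooth, complete, noncompact, PIC1 pinched manifold, so it is flat by [DLSST]. ∎

**Proof of Corollary D.** The double of $M$ is complete and flat, so it is covered by $\mathbb R^n$. The preimage of $\partial M$ is a locally finite union of disjoint, hence parallel, hyperplanes. A component of the preimage of $M$ is therefore a half-space or a slab, and it is the universal cover of $M$.

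A quotient of a slab has volume growth $O(t^{n-1})$. A quotient of a half-space is $\Gamma\times[0,\infty)$ with $\Gamma$ complete and flat. Unless $\Gamma=\mathbb R^{n-1}$, the volume growth of $\Gamma$ is $O(t^{n-2})$, and that of $M$ is again $O(t^{n-1})$. ∎

## References

- [BC] H. Brezis, J.-M. Coron, *Multiple solutions of H-systems and Rellich's conjecture*, Comm. Pure Appl. Math. 37 (1984).
- [BLOP] L. Benatti, A. León Quirós, F. Oronzio, A. Pluda, *Nonlinear potential theory and Ricci-pinched 3-manifolds*, preprint (2024).
- [BMOP] L. Benatti, C. Mantegazza, F. Oronzio, A. Pluda, *A note on Ricci-pinched three-manifolds*, preprint (2024).
- [BP] C. Bavard, P. Pansu, *Sur le volume minimal de $\mathbb R^2$*, Ann. Sci. École Norm. Sup. 19 (1986).
- [Br] H. Bray, *The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature*, thesis, Stanford (1997).
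- [CXZ] Z. Chen, G. Xu, S. Zhang, *Integrals and rigidity on manifolds with nonnegative Ricci curvature*, arXiv:2602.10393.
- [CZ] B.-L. Chen, X.-P. Zhu, *Complete Riemannian manifolds with pointwise pinched curvature*, Invent. Math. 140 (2000).
- [DLSST] A. Deruelle, M.-C. Lee, F. Schulze, M. Simon, P. Topping, *PIC1 pinched manifolds are flat or compact*, arXiv:2603.22086.
- [DSS] A. Deruelle, F. Schulze, M. Simon, *Initial stability estimates for Ricci flow and three dimensional Ricci-pinched manifolds*, arXiv:2203.15313.
- [He] J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris 270 (1970).
- [HK] G. Huisken, T. Koerber, *Inverse mean curvature flow and Ricci-pinched three-manifolds*, J. Reine Angew. Math. 814 (2024).
- [Ka] A. Kasue, *Ricci curvature, geodesics and some geometric properties of Riemannian manifolds with boundary*, J. Math. Soc. Japan 35 (1983).
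- [Li] P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The limit case, Part 2*, Rev. Mat. Iberoamericana 1 (1985).
- [LN] G. Liu, L. Ni, *Ricci pinching on complete Kähler manifolds*, arXiv:2610.16563.
- [Lo] J. Lott, *On 3-manifolds with pointwise pinched nonnegative Ricci curvature*, Math. Ann. 388 (2024).
- [LT] M.-C. Lee, P. Topping, *Three-manifolds with non-negatively pinched Ricci curvature*, arXiv:2204.00504.
- [Ni] L. Ni, *Is a complete Riemannian manifold with positively pinched Ricci curvature compact*, arXiv:2510.10279.
- [Pe] G. Perelman, *Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers*, in Comparison Geometry, MSRI Publ. 30 (1997).
- [Ri] T. Rivière, *Conservation laws for conformally invariant variational problems*, Invent. Math. 168 (2007).
- [SU] R. Schoen, K. Uhlenbeck, *Boundary regularity and the Dirichlet problem for harmonic maps*, J. Differential Geom. 18 (1983).
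- [We] H. Wente, *An existence theorem for surfaces of constant mean curvature*, J. Math. Anal. Appl. 26 (1969).
- [XZ] C. Xia, J. Zheng, *Ricci-pinched 3-manifolds with second-fundamental-form-pinched boundary*, arXiv:2609.23261.
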